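# Unique Cartan decomposition for arbitrary actions of relatively hyperbolic groups and mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every free ergodic probability measure preserving (pmp) action of a non-elementary relatively hyperbolic group gives a II₁ factor with a unique Cartan subalgebra. No condition is imposed on the peripheral subgroups. We prove the same for mapping class groups in every genus, for non-elementary subgroups of these groups, and for finite direct products. Together with Kida's theorem, this shows that all free ergodic pmp actions of non-sporadic mapping class groups are W\*-superrigid up to virtual conjugacy.

## 1. Introduction

A countable group $\Gamma$ is *$\mathcal C$-rigid* if, for every free ergodic pmp action $\Gamma\curvearrowright X$, the algebra $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary conjugacy.

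### Previous results

- Building on [OP] and [PV1], Popa and Vaes proved that finite products of weakly amenable, nonamenable, bi-exact groups are $\mathcal C$-rigid [PV2, Theorem 1.1]. This covers non-elementary hyperbolic groups.
- Ioana [Io] and Vaes [Va2] treated free products and many amalgamated free products.
- Chifan, Ioana and Kida treated relatively hyperbolic groups whose peripheral subgroups are finitely generated and *residually finite*. They raised the general case as a conjecture [CIK, Theorem C]. Mapping class groups of genus at most $2$ are treated in [CIK, CK].
- Boutonnet, Ioana and Peterson [BIP] proved uniqueness of *weakly compact* Cartan subalgebras for properly proximal groups, and $\mathcal C$-rigidity if the group is also weakly amenable. Mapping class groups are properly proximal [HHL]. See [OTY] for acylindrically hyperbolic groups.
- Chifan, Toyosawa and Yang [CTY] proved relative bi-exactness and relative solidity for finitely generated *exact* relatively hyperbolic groups. They also obtained a Cartan uniqueness theorem for certain such groups.

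### New results

Following [Bo2], a countable group is *relatively hyperbolic* if it acts on a connected fine hyperbolic graph with finite edge stabilizers and finitely many orbits of edges. *Fine* means that each edge lies on finitely many circuits of each length. The infinite vertex stabilizers are the conjugates of the infinite peripheral subgroups.

Throughout, $S=S_{g,p}$ is a connected orientable surface of genus $g$ with $p$ punctures, where $3g+p\ge5$.

**Theorem A.** *Let $\Gamma=\Gamma_1\times\dots\times\Gamma_n$, where each $\Gamma_i$ is one of the following:*

*(a) a weakly amenable, nonamenable, bi-exact group;*

*(b) a nonamenable subgroup of a relatively hyperbolic group that is not virtually contained in a conjugate of a peripheral subgroup;*

*(c) a subgroup of $\mathrm{Mod}(S)$ containing two independent pseudo-Anosov elements.*

*Then $\Gamma$ is $\mathcal C$-rigid.*

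With factors of type (a) only, this is [PV2, Theorem 1.1]. Type (b) includes every non-elementary relatively hyperbolic group, exact or not, so it proves the conjecture of [CIK]. To my knowledge, $\mathcal C$-rigidity of $\mathrm{Mod}(S_{g,p})$ was open for every $g\ge3$.

Theorem A follows from a structure theorem for normalizers. We write $\prec$ for Popa's intertwining [Po2].

**Theorem B.** *Let $\Gamma$ be any subgroup of a relatively hyperbolic group or of $\mathrm{Mod}(S)$. Let $\Gamma\curvearrowright(B,\tau)$ be trace preserving, let $M=B\rtimes\Gamma$, and let $q\in M$ be a nonzero projection. Let $A\subset qMq$ be amenable relative to $B$, and put $P=\mathcal N_{qMq}(A)''$. Then at least one of the following holds.*

1. *$A\prec_M B$.*
2. *$P\prec_M B\rtimes(\Gamma\cap H)$, where $H$ is a conjugate of a peripheral subgroup, respectively the stabilizer of a curve.*
3. *$P$ is amenable relative to $B$.*

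**Corollary C.** *Let $\Gamma$ be a finite product of finite index subgroups of groups $\mathrm{Mod}(S_i)$. Let $\Gamma\curvearrowright X$ and $\Lambda\curvearrowright Y$ be free ergodic pmp actions, with $\Lambda$ an arbitrary countable group. If $L^\infty(X)\rtimes\Gamma\cong L^\infty(Y)\rtimes\Lambda$, then the actions are virtually conjugate. They are conjugate if $\Gamma\curvearrowright X$ is aperiodic and no $S_i$ is $S_{1,2}$ or $S_{2,0}$.*

### Method and conventions

The finitely supported multipliers of [PV2] are replaced by multipliers whose support is only bounded in a locally infinite hyperbolic graph. Over the boundary of the graph, these are coefficients of the regular representation. Section 2 shows that this suffices, and Section 3 constructs the multipliers. For mapping class groups, the main new geometric fact is that the kernels $1_{d\le r}$ on the curve graph are Schur multipliers (Section 5).

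A kernel is a *Schur multiplier* if it has the form $\langle\xi(x),\eta(y)\rangle$ for bounded Hilbert space valued maps. Its norm is the infimum of $\|\xi\|_\infty\|\eta\|_\infty$. This norm is submultiplicative, is determined by restrictions to finite sets, and does not increase under substitutions $(x,y)\mapsto(f(x),f'(y))$. The kernel $\delta_{x,y}$ has norm $1$. In particular, finite Boolean combinations of $\{0,1\}$-valued Schur multipliers are Schur multipliers.

A function $\varphi$ on a group is a *Herz–Schur multiplier* if $\varphi(g^{-1}h)$ is a Schur multiplier. Then $u_g\mapsto\varphi(g)u_g$ is normal and completely bounded [BO, Appendix D].

## 2. A normalizer theorem

Let $\beta\Gamma$ be the space of ultrafilters on a countable group $\Gamma$, with its left and right translation actions. Its *Baire sets* form the $\sigma$-algebra generated by the clopen sets. Every unital representation of $\ell^\infty(\Gamma)=C(\beta\Gamma)$ extends canonically to bounded Baire functions, with values in the generated von Neumann algebra.

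**Definition 2.1.** Let $I$ be a countable $\Gamma$-set. We say that $(\Gamma,I)$ has *property (W)* if there is a left and right invariant Baire set $Z\subset\beta\Gamma$ with the following properties.

**(W1)** There are pairwise disjoint Baire sets $(Z_i)_{i\in I}$ that cover $\beta\Gamma\setminus Z$ and satisfy $gZ_i=Z_{gi}$.

**(W2)** There are a constant $C$, Herz–Schur multipliers $\varphi_n\to1$ pointwise, and right invariant Baire maps $\xi_n,\eta_n:Z\to\ell^2\Gamma\otimes\ell^2\mathbb N$ bounded by $C$, such that
$$\varphi_n(g)=\langle(\lambda_g\otimes1)\xi_n(\omega),\eta_n(g\omega)\rangle\qquad(g\in\Gamma,\ \omega\in Z).$$

**Theorem 2.2.** *Suppose that $(\Gamma,I)$ has property (W). Let $M=B\rtimes\Gamma$ be a tracial crossed product, let $A\subset qMq$ be amenable relative to $B$, and put $P=\mathcal N_{qMq}(A)''$. Then $A\prec B\rtimes\mathrm{Stab}(i)$ for some $i\in I$, or $P$ is amenable relative to $B$.*

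The proof of [PV2, Proposition 3.2] uses no hypothesis on $\Gamma$ or on the family of subgroups. Through the embedding $bu_g\mapsto bu_g\otimes u_g$, it reduces this dichotomy to the case of trivial actions. We therefore take $M=B\bar\otimes L\Gamma$ and assume that $A\not\prec B\bar\otimes L(\mathrm{Stab}(i))$ for every $i$.

Put
$$M_0=B\otimes_{\rm alg}\mathbb C\Gamma,\qquad \mathcal M=\langle M,e_B\rangle=B\bar\otimes\mathrm B(\ell^2\Gamma),\qquad \tau_q(x)=\tau(qx)/\tau(q).$$
Let $\mathcal G=\mathcal N_{qMq}(A)$, and write $\tilde u=u+1-q$ for $u\in\mathcal G$. Let $m_n:M\to M$ be the normal map $bu_g\mapsto\varphi_n(g)bu_g$. Since $|\varphi_n|\le C^2$, we have $\|m_n(x)-x\|_2\to0$ for every $x\in M$.

### 2.1. Two lemmas

Let $\rho$ be a unital, possibly non-normal, representation of $\mathcal M$ on a Hilbert space $\mathcal L$.

**Lemma 2.3.** *Let $\zeta\in\mathcal L$ be a unit vector whose state equals $\tau_q$ on $M$ and is invariant under $\mathrm{Ad}\,\tilde a$ for all $a\in\mathcal U(A)$. Then $\rho(1_Z)\zeta=\zeta$.*

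*Proof.* Put $p_i=\rho(1_{Z_i})$. By (W1), it suffices to show that $p_i\zeta=0$ for all $i$. Suppose that $\delta=\|p_i\zeta\|>0$. Since $p_i\in\rho(\mathcal M)''$, we have $\|p_i\rho(a)\zeta\|=\delta$ for all $a\in\mathcal U(A)$.

Put $H=\mathrm{Stab}(i)$ and $Q=B\bar\otimes LH$, and let $t$ range over representatives of $\Gamma/H$. Choose a finite set $F$ with $\|\sum_{t\notin F}p_{ti}\zeta\|<\delta/2$. For $x\in M_0$,
$$p_i\rho(x)=p_i\rho(x)\sum_tp_{ti},\qquad p_i\rho(x)p_{ti}=p_i\rho(E_Q(xu_t)u_t^*).$$
Hence, if also $\|x\|\le1$,
$$\|p_i\rho(x)\zeta\|\le\tau(q)^{-1/2}\sum_{t\in F}\|E_Q(xu_t)\|_2+\delta/2 .$$
Both sides are $\|\cdot\|_2$-continuous. By Kaplansky's theorem the inequality holds on the unit ball of $M$. Thus $\sum_{t\in F}\|E_Q(au_t)\|_2\ge\delta\tau(q)^{1/2}/2$ for all $a\in\mathcal U(A)$. This gives $A\prec Q$, a contradiction. ∎

Let $\mathcal L_0$ be the closed subspace of vectors in $\rho(1_Z)\mathcal L$ whose vector functional is normal on $B$. It is invariant under $\rho(B)$ and under every operator commuting with $\rho(B)$ and $\rho(1_Z)$. On $\mathcal H=\mathcal L_0\otimes\ell^2\Gamma\otimes\ell^2\mathbb N$ there is a **normal** representation of $\mathcal M$,
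$$\sigma(b\otimes T)=\rho(b)\otimes T\otimes1 .$$
Let $\xi_n^{t,j}$ be the coordinate functions of $\xi_n$, extended by $0$ outside $Z$. Define $X_n:\mathcal L_0\to\mathcal H$ by
$$X_n\zeta=\sum_{t,j}\rho(u_t^*)\rho(\xi_n^{t,j})\zeta\otimes\delta_t\otimes\delta_j .$$
Define $Y_n$ in the same way from $\eta_n$. Then $\|X_n\|,\|Y_n\|\le C$.

**Lemma 2.4.** *(i) Suppose that $T$ commutes with $\rho(M_0)$ and with $\rho(f)$ for every bounded right invariant Baire function $f$. Then $X_n$ and $Y_n$ intertwine $T$ with $T\otimes1\otimes1$.*

*(ii) Let $\mathcal K\subset\mathcal L_0$ be a closed $\rho(M)$-invariant subspace on which $M$ acts normally. Then*
$$\langle\sigma(x)X_n\zeta,Y_n\zeta'\rangle=\langle\rho(m_n(x))\zeta,\zeta'\rangle\qquad(x\in M,\ \zeta,\zeta'\in\mathcal K).$$

*Proof.* Part (i) is immediate. For (ii), use $u_g^*fu_g=f(g\,\cdot)$ and (W2) to obtain, on $\mathcal L_0$,
$$Y_n^*\sigma(bu_g)X_n=\rho(bu_g)\,\rho\Big(\sum_{t,j}\overline{\eta_n^{gt,j}(g\,\cdot)}\,\xi_n^{t,j}\Big)=\varphi_n(g)\rho(bu_g).$$
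This proves the formula for $x\in M_0$. Both sides of the formula are normal in $x$. ∎

### 2.2. Relative weak compactness

Let $N$ be the universal von Neumann algebra generated by commuting unital normal copies of $B$ and $A^{\rm op}$. Put $\mathcal N=N\bar\otimes L\Gamma\supset M$ and $\theta(a)=a^{\rm op}\otimes1$.

For $u\in\mathcal G$, let $\gamma_u$ be the automorphism of $N$ that fixes $B$ and sends $a^{\rm op}$ to $(uau^*)^{\rm op}$. We also write $\gamma_u$ for $\gamma_u\otimes\mathrm{id}$, which fixes $M$ pointwise. Put
$$\alpha_u=\mathrm{Ad}\,\tilde u\circ\gamma_u\in\mathrm{Aut}(\mathcal N),\qquad w_a=\tilde a^*\theta(a)\in\mathcal U(\mathcal N)\quad(a\in\mathcal U(A)).$$

**Proposition 2.5.** *There is a state $\Omega$ on $\mathcal N$ such that $\Omega|_M=\tau_q$, $\Omega\circ\alpha_u=\Omega$ for $u\in\mathcal G$, and $\Omega(w_a)=1$ for $a\in\mathcal U(A)$.*

The averaging in the proof adapts Ozawa's argument [Oz2] and its relative version in [PV1].

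*Proof.* **Step 1: vector fields.** By relative amenability, $\tau_q$ extends to an $A$-central state on $\mathcal M$. Let $(\rho,\mathcal L,\zeta)$ be its GNS triple. The formula $\rho(T)\zeta\mapsto\rho(Ta)\zeta$ defines a unital normal right action of $A$ commuting with $\rho(\mathcal M)$. So $N$ acts normally on $\mathcal L_0$, and $\mathcal N$ acts normally on $\mathcal H$, extending $\sigma|_M$.

By Lemma 2.3, $\zeta\in\mathcal L_0$. Hence $\overline{\rho(M)\zeta}=\overline{\rho(M_0)\zeta}\subset\mathcal L_0$. Fix $n$, and for $v\in\mathcal G$ put $V_0(v)=X_n\rho(v)\zeta$ and $W_0(v)=Y_n\rho(v)\zeta$.

For a function $V:\mathcal G\to\mathcal H$, put $V^u(v)=\tilde u^*V(uv)$. Fix a finite set $F\subset\mathcal G$ containing the identity $q$, and define
$$V_{k+1}=\frac1{|F|}\sum_{u\in F}V_k^u,\qquad W_{k+1}=\frac1{|F|}\sum_{u\in F}W_k^u .$$
These functions are bounded by $C$. By Lemma 2.4 and induction, for $x\in M$, $a\in\mathcal U(A)$ and $v,v'\in\mathcal G$,
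$$V_k(va)=\theta(a)V_k(v),\qquad W_k(va)=\theta(a)W_k(v),\tag{2.1}$$
$$\langle x\theta(a)V_k(v),W_k(v')\rangle=\tau_q(v'^*\psi_{n,k}(x)va).\tag{2.2}$$
Here $\psi_{n,k}$ is the average of the maps $x\mapsto\tilde u_1^*m_n(\tilde u_1x\tilde u_2^*)\tilde u_2$, where $u_1,u_2$ run over words of length $k$ in $F$.

Define $\mu_{n,k}\in\mathcal N_*$ by
$$\mu_{n,k}(T)=\langle\gamma_v^{-1}(T)V_k(v),W_k(v)\rangle .$$
Its norm is at most $C^2$. By (2.2), $\mu_{n,k}(x\theta(a))=\tau_q(\psi_{n,k}(x)a)$. By normality, $\mu_{n,k}$ therefore **does not depend on $v$**.

Computing with $uv$ in place of $v$ gives the first identity below. The other two follow from (2.1) and $av=v(v^*av)$.
$$\begin{aligned}
\mu_{n,k}(\alpha_u(T))&=\langle\gamma_v^{-1}(T)V_k^u(v),W_k^u(v)\rangle,\\
\mu_{n,k}(Tw_a)&=\langle\gamma_v^{-1}(T)V_k^a(v),W_k(v)\rangle,\\
\mu_{n,k}(w_a^*T)&=\langle\gamma_v^{-1}(T)V_k(v),W_k^a(v)\rangle .
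\end{aligned}\tag{2.3}$$

**Step 2: an invariant functional.** Let $\varepsilon>0$. Put $\Xi_k=V_k\oplus W_k$ and $s_k=\sup_v\|\Xi_k(v)\|^2$. The sequence $s_k$ is nonincreasing and $s_0\le2C^2$. So $s_k-s_{k+1}<\varepsilon$ for some $k\le2C^2/\varepsilon$. Choose $v$ with $\|\Xi_{k+1}(v)\|^2>s_k-\varepsilon$. Then
$$\frac1{|F|}\sum_{u\in F}\|\Xi_k^u(v)-\Xi_{k+1}(v)\|^2=\frac1{|F|}\sum_{u\in F}\|\Xi_k^u(v)\|^2-\|\Xi_{k+1}(v)\|^2<\varepsilon .$$
Since $q\in F$, it follows that $\|\Xi_k^u(v)-\Xi_k(v)\|\le2\sqrt{|F|\varepsilon}$ for $u\in F$. For $u\in F$ and $a\in F\cap\mathcal U(A)$, the three functionals in (2.3) are thus within $4C\sqrt{|F|\varepsilon}$ of $\mu_{n,k}$.

The bound on $k$ does not depend on $n$. Hence $\mu_{n,k}(x)\to\tau_q(x)$ for $x\in M$ as $n\to\infty$. Take weak\* cluster points, first as $n\to\infty$, then as $\varepsilon\to0$, then as $F$ increases to $\mathcal G$. We obtain $\mu\in\mathcal N^*$ with
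$$\mu|_M=\tau_q,\qquad\mu\circ\alpha_u=\mu,\qquad\mu(\cdot\,w_a)=\mu=\mu(w_a^*\,\cdot).$$

**Step 3: positivity and normalization.** Let $\nu$ be the positive part of the self-adjoint part of $\mu$. It is $\alpha$-invariant by uniqueness of the Jordan decomposition, and $\nu|_M\ge\tau_q$. Let $e\in\mathcal N^{**}$ be the spectral projection of $w_a$ at $1$. The mean ergodic theorem gives $\mu=\mu(e\cdot e)$. So $\nu$ is supported under $e$, and $\nu(\cdot\,w_a)=\nu$.

Let $z\in M^{**}\subset\mathcal N^{**}$ be the central projection of $M^{**}$ supporting the normal functionals. It is $\alpha$-invariant and commutes with $M$ and $\theta(A)$. Thus $\nu'=\nu(z\cdot z)$ has the same invariance properties as $\nu$. Moreover $\nu'|_M=\tau(h\,\cdot)$ for some $h\in L^1(M)$ with $h\ge q/\tau(q)$.

By $\alpha$-invariance, $h$ commutes with every $\tilde u$, and in particular with $q$. Therefore $y=(\tau(q)hq)^{-1/2}$, computed in the corner $q$, is a bounded element of $P'\cap qMq$. It is fixed by $\alpha$ and commutes with every $w_a$. The functional $\Omega=\nu'(y\cdot y)$ is the required state. ∎

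### 2.3. End of the proof of Theorem 2.2

Represent $\mathcal N$ in standard form on $L^2(N)\otimes\ell^2\Gamma$, with modular conjugation $J$. Let $U_u$ be the canonical implementation of $\gamma_u$. It acts only on the factor $L^2(N)$, and it commutes with $M$ and $JMJ$. The canonical implementation of $\alpha_u$ is $\tilde u\,t_u$, where $t_u=J\tilde uJ\,U_u$.

By Day's convexity argument, $\Omega$ is a weak\* limit of normal states $\omega_j$ with $\|\omega_j\circ\alpha_u-\omega_j\|\to0$ for all $u$. Their vectors in the positive cone define a unit vector $\zeta$ in an ultrapower $\mathcal L$ of $L^2(N)\otimes\ell^2\Gamma$. Bounded operators act diagonally on $\mathcal L$. From now on $\rho$ denotes the resulting representation of $\mathcal M$, and we omit it from the notation.

Proposition 2.5 and the Powers–Størmer inequality give
$$\tilde u\,t_u\zeta=\zeta,\qquad\tilde a\zeta=\theta(a)\zeta,\qquad\langle x\zeta,\zeta\rangle=\langle Jx^*J\zeta,\zeta\rangle=\tau_q(x)\quad(x\in M).$$
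Since $\theta(A)$ commutes with $\mathcal M$, Lemma 2.3 applies, and $\zeta\in\mathcal L_0$.

Let $\mathcal R_0$ be the $*$-algebra generated by $JM_0J$ and the $U_u$. Its elements commute with $M$ and with all bounded right invariant Baire functions. Let $\mathcal K$ be the closed span of $M\,JMJ\,\zeta$. Both $M$ and $JMJ$ act normally on $\mathcal K$. So $M_0\,JM_0J\,\zeta$ is total in $\mathcal K$, and $\mathcal K\subset\mathcal L_0$. The identity $\tilde u\,t_u\zeta=\zeta$ shows that the $U_u$ preserve $\mathcal K$. Put $\mathcal R=(\mathcal R_0|_{\mathcal K})''$. This algebra commutes with $M$ and contains every $t_u|_{\mathcal K}$.

Define $E_n:\mathcal K\oplus\mathcal K\to\mathcal H$ by $E_n(\zeta',\zeta'')=X_n\zeta'+Y_n\zeta''$. The completely positive map $E_n^*\sigma(\cdot)E_n$ on $\mathcal M$ has norm at most $2C^2$. By Lemma 2.4(i), its range commutes with the diagonal action of $\mathcal R_0$, hence with that of $\mathcal R$. The product of the two maps therefore has norm at most $2C^2$ on $\mathcal M\otimes_{\max}\mathcal R$ [BO, Theorem 3.5.3]. By Lemma 2.4(ii), for $x_j\in M$ and $r_j\in\mathcal R$,
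$$\Big|\sum_j\langle m_n(x_j)r_j\zeta,\zeta\rangle\Big|\le2C^2\Big\|\sum_jx_j\otimes r_j\Big\|_{\mathcal M\otimes_{\max}\mathcal R}.$$

Let $n\to\infty$. The unital positive functional $x\otimes r\mapsto\langle xr\zeta,\zeta\rangle$ on $M\otimes_{\rm alg}\mathcal R$ is bounded for the norm of $\mathcal M\otimes_{\max}\mathcal R$. It therefore extends to a state $\Psi$ on $\mathcal M\otimes_{\max}\mathcal R$.

Since $\Psi(\tilde u\otimes t_u)=1$, the state $\Psi(\cdot\otimes1)$ on $\mathcal M$ is invariant under every $\mathrm{Ad}\,\tilde u$. It equals $\tau_q$ on $M$. By Cauchy–Schwarz and the $\|\cdot\|_2$-density of $\operatorname{span}\mathcal G$ in $P$, it is $P$-central. So $P$ is amenable relative to $B$. ∎

## 3. A geometric criterion

Let $\Gamma$ act on a countable connected hyperbolic graph $K$, with metric $d$ and base vertex $o$. Write $B(x,r)$ for closed balls of vertices and $(x|y)_z$ for Gromov products. Fix an integer $\delta\ge1$ such that geodesics from $z$ to $x$ and from $z$ to $y$ stay within distance $\delta$ up to time $(x|y)_z$. Then triangles are $\delta$-slim and quadrilaterals are $2\delta$-slim.

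We consider three conditions.

**(S)** For each $r$, the kernel $1_{d(x,y)\le r}$ is a Schur multiplier. No bound on its norm is required.

**(T)** There is a $\Gamma$-invariant family $\mathcal T$ of geodesics, closed under reversal and subpaths, that joins any two vertices. Moreover there are positive integers $\kappa,D$ such that, whenever $r+\kappa\le i\le d(a,b)-r-\kappa$, at most $D$ vertices at distance $i$ from $a$ lie on members of $\mathcal T$ from $B(a,r)$ to $B(b,r)$.

**(F)** For some $m\ge1$, pairs of vertices at distance $m$ have finite stabilizers.

Define
$$Z=\{\omega\in\beta\Gamma:\ \text{for every }R\text{ there is a vertex }v\text{ with }(ho|v)_o\ge R\text{ for }\omega\text{-almost all }h\}.\tag{3.1}$$
This is a Baire set. It is left and right invariant, because $(gho|gv)_o$ and $(hgo|v)_o$ are both at least $(ho|v)_o-d(o,go)$.

**Proposition 3.1.** *Under (S), (T) and (F), the set $Z$ satisfies (W2).*

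The first of two lemmas follows the pattern of Ozawa's construction for bounded degree graphs [Oz1]. Condition (S) handles the centre of a triangle, where (T) gives no control.

**Lemma 3.2.** *There are finitely supported functions $f_N$ on the nonnegative integers, tending to $1$ pointwise, such that the kernels $f_N(d(x,y))$ have uniformly bounded Schur norms.*

*Proof.* This is trivial if $K$ is bounded. Otherwise fix $N$ and a finite set of vertices, over which $x$ and $y$ will range. Choose a vertex $z$ at distance at least $N$ from this set. Put $|x|=d(x,z)$, and fix geodesics $x=x_0,x_1,\dots$ from $x$ to $z$. The constants below do not depend on these choices.

Put $s=\delta+\kappa$. For $0\le k\le N$, put $k'=k-\delta-1$ and define a set $T(x,k)$ as follows.

- If $k'\ge2s$, take the vertices at distance $k'-s$ from $x$ on members of $\mathcal T$ from $x$ to $B(x_{k'},\delta)$. If $k'<2s$, take $\{x\}$.
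- If $k\ge\delta$, add the vertex $x_{k-\delta}$.

By (T), $1\le|T(x,k)|\le D+1$. Also $0\le k-d(x,a)\le2s+\delta+1$ for $a\in T(x,k)$.

Define a $\{0,1\}$-valued kernel $w$ by setting $w((x,k),(y,l))=1$ exactly when some $a\in T(x,k)$ and $b\in T(y,l)$ satisfy
$$d(a,b)\le(k-d(x,a))+(l-d(y,b)).\tag{3.2}$$
Enumerate each set $T(x,k)$, with repetitions, and separate the boundedly many values of the two brackets. This expresses $w$ as a fixed Boolean combination of one-variable conditions and substitutions into finitely many kernels $1_{d\le r}$. By (S), $w=\langle\xi(x,k),\eta(y,l)\rangle$ with $\|\xi\|_\infty\|\eta\|_\infty\le C_0$, for a uniform constant $C_0$.

Put
$$\chi_{k,l}(x,y)=\big\langle\xi(x,k)\otimes\delta_{|x|-k},\ \eta(y,l)\otimes(\delta_{|y|-l}+\delta_{|y|-l+1})\big\rangle .$$
We claim that
$$\sum_{k+l=n}\chi_{k,l}(x,y)=1_{d(x,y)\le n}\qquad(0\le n\le N).\tag{3.3}$$
If $d(x,y)>n$, all terms vanish by (3.2). Suppose $d(x,y)\le n$. Only $k=\lfloor(n+|x|-|y|)/2\rfloor$ and $l=n-k$ can contribute, and both lie in $[0,n]$. We must verify (3.2) for this pair.

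Put $k_0=(y|z)_x$, $l_0=(x|z)_y$ and $t=(n-d(x,y))/2$. Then $k_0+l_0=d(x,y)$, and
$$k_0+t-\tfrac12\le k\le k_0+t,\qquad l_0+t\le l\le l_0+t+\tfrac12 .$$

If $t\ge\delta+1$, take $a=x_{k-\delta}$ and $b=y_{l-\delta}$. Their distances from $z$ differ by at most $1$ and are at most $(x|y)_z$. So $d(a,b)\le\delta+1\le2\delta$, which is (3.2).

If $t\le\delta+\frac12$, then $k'\le k_0$ and $l'\le l_0$. Take $\gamma\in\mathcal T$ from $x$ to $y$. When $k'\ge2s$, we have $\gamma(k')\in B(x_{k'},\delta)$, so $\gamma(k'-s)\in T(x,k)$. In either case $\gamma$ contains some $a\in T(x,k)$ with $d(x,a)\le k_0$. Likewise it contains some $b\in T(y,l)$ with $d(y,b)\le l_0$. Hence $d(x,a)+d(a,b)+d(b,y)=d(x,y)\le n$. This proves (3.3).

Let $0<r<1$. Since the vectors $\delta_j$ are orthogonal, $(1-r)\sum_{k,l\le N}r^{k+l}\chi_{k,l}$ has Schur norm at most $2C_0(1-r)/(1-r^2)\le2C_0$. Remove the terms with $k+l>N$ and use (3.3). We find that
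$$\max\big(r^{d(x,y)}-r^{N+1},0\big)=(1-r)\sum_{k+l\le N}r^{k+l}\chi_{k,l}(x,y)$$
has Schur norm at most $2C_0(1+(N+1)^2r^N)$. Take $r=e^{-1/\sqrt N}$. ∎

Let $\mathcal P$ be the set of ordered pairs of vertices at distance $m$.

**Lemma 3.3.** *For every integer $R\ge4\delta+\kappa+m$ there are right invariant Baire maps $\alpha,\beta:Z\to\ell^2(\mathcal P)$, bounded independently of $R$, such that $\langle g\alpha(\omega),\beta(g\omega)\rangle=1$ whenever $d(o,go)\le R$.*

*Proof.* Let $E_i(x,\omega)$ be the set of $(v,v')\in\mathcal P$ for which there is $s$ with the following property: for $\omega$-almost all $h$, some $\gamma\in\mathcal T$ from $x$ to $B(ho,s)$ has $(\gamma(i),\gamma(i+m))=(v,v')$.

Membership in this set is a Baire condition on $\omega$. We have $E_i(gx,g\omega)=gE_i(x,\omega)$. Since $s$ is arbitrary, we also have $E_i(x,\omega g)=E_i(x,\omega)$. Put
$$E(\omega)=\bigcup_{4R\le i<5R}E_i(o,\omega),\qquad F(\omega)=\bigcup_{x\in B(o,R)}\ \bigcup_{4R\le i<5R}E_i(x,\omega).$$

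*Lower bound.* Let $\omega\in Z$ and $4R\le i<5R$, and put $j=i+m+\delta+\kappa$. By (3.1), there is a vertex $b$ with $d(o,b)=j$ such that, for $\omega$-almost all $h$, geodesics from $o$ to $ho$ are in $B(b,\delta)$ at time $j$. For those in $\mathcal T$, condition (T) leaves finitely many possibilities for $(\gamma(i),\gamma(i+m))$. One of these occurs $\omega$-almost always. So the sets $E_i(o,\omega)$ are nonempty. They are disjoint, and hence $|E(\omega)|\ge R$.

*Upper bound.* Take finitely many elements of $F(\omega)$. They are all realized with one value of $s$ and one $h$ satisfying $d(o,ho)>s+20R$. Let $b\in[o,ho]$ be at distance $10R$ from $o$. By slimness of quadrilaterals, each realizing geodesic $\gamma$ satisfies $d(\gamma(10R),b)\le R+4\delta\le2R$.

So each of our pairs $(v,v')$ lies on a member of $\mathcal T$ from $B(o,2R)$ to $B(b,2R)$. Moreover $3R\le d(o,v)<6R$, $3R\le d(o,v')\le7R$, and these two distances differ by at most $m$. Condition (T) gives $|F(\omega)|\le3(2m+1)D^2R$.

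Put $\alpha(\omega)=R^{1/2}|E(\omega)|^{-1}1_{E(\omega)}$ and $\beta(\omega)=R^{-1/2}1_{F(\omega)}$. These are bounded independently of $R$. If $d(o,go)\le R$, then $gE(\omega)\subset F(g\omega)$, which gives the formula. ∎

*Proof of Proposition 3.1.* Put $\varphi_N(g)=f_N(d(o,go))$. By Lemma 3.2, $\varphi_N(st^{-1})=\langle a(t),b(s)\rangle$ for maps $a,b:\Gamma\to\ell^2\mathbb N$ bounded independently of $N$.

Take $\alpha,\beta$ from Lemma 3.3, with $R$ so large that $f_N$ is supported in $[0,R]$. By (F), $\ell^2(\mathcal P)$ embeds equivariantly in $\ell^2(\Gamma,\ell^2\mathbb N)$. Define
$$\xi_N(\omega)(t)=\alpha(\omega)(t)\otimes a(t),\qquad\eta_N(\omega)(t)=\beta(\omega)(t)\otimes b(t).$$
Then $\langle(\lambda_g\otimes1)\xi_N(\omega),\eta_N(g\omega)\rangle=\varphi_N(g)\langle g\alpha(\omega),\beta(g\omega)\rangle=\varphi_N(g)$. ∎

## 4. Relatively hyperbolic groups

Let $K$ be the fine hyperbolic graph of a relatively hyperbolic group, and let $\Gamma$ be any subgroup. Put $L=250\delta$. Call two edges *linked* if they are equal or lie on a common circuit of length at most $L$. Since the ambient group has finitely many orbits of edges, each edge is linked to at most $D_0$ edges, for some constant $D_0$.

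The next lemma is a known type of thinness statement; compare [MY]. We include a proof.

**Lemma 4.1.** *In a geodesic triangle, every edge of one side is linked to an edge of the other two sides.*

*Proof.* Put $\Lambda=[a,c]\cup[b,c]$. Let $e=uu'$ be an edge of $[a,b]$ not in $\Lambda$, with $u$ nearer to $a$.

From $u$, follow $[a,b]$ towards $a$ for $10\delta$ steps, stopping if $a$ is reached. If $a$ is not reached, continue to $\Lambda$ by a path of length at most $\delta$. Call the resulting path $p_1$ and its endpoint $a'$. Construct $p_2$ and $b'$ in the same way from $u'$ towards $b$. These two paths are vertex-disjoint and lie in $B(a',23\delta)$.

Join $a'$ to $b'$ by a path $p_3$ as follows. If they lie on the same side of $\Lambda$, use that side. Otherwise go from $a'$ towards $c$ for $100\delta$ steps, stopping if $c$ is reached. If $c$ is not reached, cross to the other side by a path of length at most $\delta$. This is possible because $(a'|b')_c\ge d(c,a')-23\delta$. Then follow the other side to $b'$.

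The path $p_3$ has length at most $224\delta$. The crossing path, if present, is disjoint from $p_1\cup p_2$. So $p_3$ avoids $e$, and every edge of $p_3$ that meets $p_1$ lies in $\Lambda$. Take a shortest arc inside $p_3$ from $p_1$ to $p_2$. Close it up using $e$ and arcs in $p_1$ and $p_2$. This gives a circuit of length at most $L$ through $e$ and an edge of $\Lambda$. ∎

**Proposition 4.2.** *If $I$ is the vertex set of $K$, then $(\Gamma,I)$ has property (W).*

*Proof.* Condition (F) holds with $m=1$.

**(T).** Take all geodesics and $\kappa=2L+1$. Let $v\in[a',b']$ be a vertex as in (T), where $a'\in B(a,r)$ and $b'\in B(b,r)$. It is at distance more than $2L$ from $[a,a']$ and $[b,b']$. By Lemma 4.1, an edge of $[a',b']$ at $v$ is linked to an edge of $[a,b']$, which is linked to an edge of $[a,b]$. For given $i=d(a,v)$, there are at most $4L+1$ choices for the last edge. So $D=2(4L+1)D_0^2$ works.

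**(S).** Fix geodesics $[x,o]$. Let $N(x)$ consist of $x$ and the endpoints of all edges linked to an edge of $[x,o]$. The size of $N(x)\cap B(x,r)$ is bounded in terms of $r$.

On a geodesic from $x$ to $y$, let $w$ be the last vertex in $N(x)$. Then $w\in N(y)$. Indeed, either $w=y$, or Lemma 4.1 shows that the next edge is linked to an edge of $[y,o]$. Hence $d(x,y)\le r$ if and only if some $w\in N(x)\cap N(y)$ has $d(x,w)+d(w,y)\le r$. Enumerating the sets $N(x)\cap B(x,r)$ expresses this as a finite Boolean combination of one-variable conditions and equalities $f(x)=f'(y)$.

By Proposition 3.1, (W2) holds for the set $Z$ in (3.1).

**(W1).** Let $Z_v$ be the set of $\omega$ such that no neighbour $v'$ of $v$ satisfies $d(v',ho)<d(v,ho)$ for $\omega$-almost all $h$. These are Baire sets, and $gZ_v=Z_{gv}$.

If $\omega$ lies in no $Z_v$, we obtain inductively a path $o=v_0,v_1,\dots$ with $d(v_R,ho)=d(o,ho)-R$ for $\omega$-almost all $h$. Then $(ho|v_R)_o=R$, so $\omega\in Z$.

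It remains to prove disjointness. Suppose that $\omega\in Z_v\cap Z_w$ with $v\ne w$. By symmetry, assume $d(v,ho)\ge d(w,ho)$ for $\omega$-almost all $h$. For such $h$, a geodesic $[w,ho]$ avoids $v$.

Fix a geodesic $[v,w]$. Follow $[v,ho]$ for $d(v,w)+\delta+1$ steps, stopping if $ho$ is reached. If $ho$ is not reached, slimness provides a path of length at most $\delta$ to $[w,ho]$, and this path avoids $v$. Return along $[w,ho]$ to $w$, and then along $[v,w]$ to $v$.

This closed path has length bounded independently of $h$, and it meets $v$ only at its ends. So the first edges of $[v,ho]$ and $[v,w]$ are equal or lie on a common circuit of bounded length. By fineness there are finitely many possibilities for the first edge of $[v,ho]$. One of them occurs $\omega$-almost always, contradicting $\omega\in Z_v$. ∎

## 5. Mapping class groups

Let $G=\mathrm{Mod}(S)$. Let $K$ be the curve graph of $S$, which is hyperbolic [MM1].

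### 5.1. Standard facts

A *domain* is an isotopy class of connected essential subsurfaces other than pairs of pants. Annuli and $S$ itself are allowed. Write $U\sqsubseteq Y$ if $U$ can be isotoped into $Y$; this includes the annuli around components of $\partial Y$. Write $U\sqsubset Y$ if also $U\ne Y$. Two domains are nested, or disjoint, or they *overlap*, meaning that the boundary of each has nonempty projection to the other.

For a proper domain $Y$, let $G_Y$ be generated by the Dehn twists about curves in $Y$, including its boundary curves. Put $G_S=G$. Then $fG_Yf^{-1}=G_{fY}$, and $U\sqsubseteq Y$ implies $G_U\subset G_Y$. If $Y$ and $Y'$ are disjoint, then $G_Y$ preserves $Y'$ and commutes with $G_{Y'}$.

Fix a complete clean marking $\mu$. Let $d_U(\nu,\nu')$ be the diameter of the union of the projections of $\nu$ and $\nu'$ to the curve graph $\mathcal C(U)$ [MM2]. We use the following facts.

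**(M1)** [Be, Theorem 4.3] There is a constant bounding $\min\{d_U(\partial U',\nu),d_{U'}(\partial U,\nu)\}$ for all overlapping $U,U'$ and all complete markings $\nu$.

**(M2)** [MM2] For a fixed marking or multicurve $\nu$, the numbers $d_U(\mu,\nu)$ are bounded over all $U$ to which $\nu$ projects. For each $R$, the set $\{g\in G:\sup_Ud_U(\mu,g\mu)\le R\}$ is finite.

**(M3)** (Product regions; see [BM, §2].) For each proper domain $Y$ there is $C_Y$ such that:

- (a) for every complete marking $\nu$, some $a\in G_Y$ satisfies $d_U(a\mu,\nu)\le C_Y$ for all $U\sqsubseteq Y$;
- (b) $d_U(a\mu,\mu)\le C_Y$ for all $a\in G_Y$ and all $U\not\sqsubseteq Y$.

For (a), one projects $\nu$ to a marking of $Y$, uses that $G_Y$ has finitely many orbits of clean markings of $Y$, and adjusts by boundary twists. For (b), if $\partial Y$ projects to $U$, one uses $a\partial Y=\partial Y$ and (M2). Otherwise $U$ is disjoint from $Y$ and is not a boundary annulus of $Y$, so $G_Y$ moves points of $\mathcal C(U)$ a uniformly bounded distance.

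A *product set* is a set $G_{Y_1}\cdots G_{Y_k}f$ with $k\ge0$, $f\in G$ and all $Y_i$ proper. Products of product sets are product sets.

**Lemma 5.1.** *Let $Y$ be a non-annular domain, possibly $S$, and let $c,c'$ be vertices of $\mathcal C(Y)$. Then $\{a\in G_Y:d_{\mathcal C(Y)}(c,ac')\le r\}$ is a finite union of product sets with $Y_i\sqsubset Y$ and $f\in G_Y$.*

*Proof.* Let $H_v$ be the stabilizer of a vertex $v$ in $G_Y$. The group $G_Y$ has finitely many orbits of oriented edges in $\mathcal C(Y)$, so $H_v$ has finitely many orbits of neighbours of $v$.

By induction on length, there are finitely many paths $(c=v_0,\dots,v_j)$, $j\le r$, such that every path of length at most $r$ from $c$ has the form
$$(v_0,\ s_0v_1,\ \dots,\ s_0\cdots s_{j-1}v_j),\qquad s_i\in H_{v_i}.$$
Conversely, every sequence of this form is a path. Our set is therefore the union of the sets $H_{v_0}\cdots H_{v_j}f$, over those paths in the list for which some $f\in G_Y$ satisfies $fc'=v_j$.

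Finally, $H_v$ contains with finite index a product of commuting groups $G_U$ with $U\sqsubset Y$. Here $U$ runs over the non-pants components of $Y$ cut along $v$, and over the annuli around $v$ and $\partial Y$. ∎

### 5.2. Product sets are multipliers

**Theorem 5.2.** *The indicator function of every product set $\Pi\subset G$ is a Herz–Schur multiplier.*

The idea of rewriting products of subsurface groups in an ultrapower is inspired by [DKN]. We use no result from that paper.

*Proof.* By (M3a), for each proper $Y$ and each $g\in G$ we can choose $\mathfrak g_Y(g)\in gG_Y$ with
$$d_U(\mathfrak g_Y(g)\mu,\mu)\le C_Y\qquad\text{for all }U\sqsubseteq gY.$$
A *scheme* $\sigma$ is a finite sequence of operations of the forms $g\mapsto\mathfrak g_Y(g)$ and $g\mapsto gf$. It defines a map $\sigma:G\to G$. Let $Q_\sigma$ be the product, in order, of the corresponding sets $G_Y$ and $\{f\}$. Then $g^{-1}\sigma(g)\in Q_\sigma$.

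Call a pair of schemes $(\sigma,\sigma')$ *admissible* if $Q_\sigma Q_{\sigma'}^{-1}\subset\Pi$. For such a pair, $\sigma(g)=\sigma'(h)$ implies $g^{-1}h\in\Pi$. We claim that finitely many admissible pairs $(\sigma_i,\sigma_i')$ detect in this way all $(g,h)$ with $g^{-1}h\in\Pi$. The theorem follows, because then
$$1_\Pi(g^{-1}h)=1-\prod_i\big(1-\delta_{\sigma_i(g),\sigma_i'(h)}\big).$$

Suppose the claim fails. Enumerate the countably many admissible pairs. Choose $(g_n,h_n)$ with $g_n^{-1}h_n\in\Pi$ that is detected by none of the first $n$ pairs. Let ${}^*G\supset G$ be the ultrapower along a free ultrafilter on $\mathbb N$. We obtain $\mathbf g,\mathbf h\in{}^*G$ with
$$\mathbf g^{-1}\mathbf h\in{}^*\Pi,\qquad\sigma(\mathbf g)\ne\sigma'(\mathbf h)\ \text{ for every admissible pair}.\tag{5.1}$$
Below, "bounded" means bounded along the ultrafilter, and $Y,Y'$ denote ordinary proper domains.

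**Descents and paths.** Let $g=(g_n)\in{}^*G$.

- $Y$ is *active at $g$* if $d_{g_nY}(g_n\mu,\mu)$ is not bounded.
- $g$ is *$Y$-reduced* if $\sup_{U\sqsubseteq g_nY}d_U(g_n\mu,\mu)$ is bounded.
- A step from $g$ to $g'$ is a *$Y$-descent* if $g^{-1}g'\in{}^*G_Y$, the domain $Y$ is active at $g$, and $g'$ is $Y$-reduced. The reverse step is a *$Y$-ascent*.

The element $\mathfrak g_Y(g)$ is always $Y$-reduced. Moreover,
$$g',g''\text{ are }Y\text{-reduced and }g'^{-1}g''\in{}^*G_Y\quad\Longrightarrow\quad g'^{-1}g''\in G_Y.\tag{5.2}$$
Indeed, the distances $d_U(g'\mu,g''\mu)$ are uniformly bounded: by reducedness for $U\sqsubseteq g'Y$, and by (M3b) for the other $U$. Now apply (M2).

A *path* is a finite succession of descents, ascents and constant steps $g\to gf$ with $f\in G$. A $Y$-descent or $Y$-ascent has label $G_Y$, and a constant step has label $\{f\}$. The *label* of a path is the product of the labels of its steps. Its *length* is the number of nonconstant steps.

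By (M2), right multiplication by $f^{-1}\in G$ turns a $Y$-descent into an $fY$-descent. So constant steps can be moved to the end of a path. This changes neither the label nor the pattern of descents and ascents.

**Step 1. If $g^{-1}h\in{}^*G_Y$, some path from $g$ to $h$ has label contained in $G_Y$.**

We use induction along $\sqsubset$. Let $p$ be a $Y$-reduced element of $g\,{}^*G_Y=h\,{}^*G_Y$. By symmetry it suffices to join $g$ to $p$. If $Y$ is active at $g$, a single descent does this.

Otherwise $d_Y(\mu,g^{-1}p\mu)$ is bounded. If $Y$ is an annulus, then $g^{-1}p\in G_Y$, and a constant step suffices. If not, Lemma 5.1 gives $g^{-1}p=a_1\cdots a_kf$ with $a_i\in{}^*G_{Y_i}$, $Y_i\sqsubset Y$ and $f\in G_Y$. Apply the induction hypothesis to each $a_i$.

**Step 2. Removing peaks.**

By Step 1, there are paths from $\mathbf g$ to $\mathbf h$ with label contained in $\Pi$. Choose one of minimal length. Among these, minimize the number of pairs consisting of an ascent and a later descent. Move all constant steps to the end.

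Suppose that an ascent is immediately followed by a descent. Then there are consecutive points $a,c,b$ such that $c\to a$ is a $Y$-descent and $c\to b$ is a $Y'$-descent. Both $Y$ and $Y'$ are active at $c$. There are four cases.

*$Y$ and $Y'$ overlap.* The number $d_{cY}(c\partial Y',c\mu)=d_Y(\partial Y',\mu)$ is bounded, so $d_{cY}(c\partial Y',\mu)$ is not bounded. Likewise $d_{cY'}(c\partial Y,\mu)$ is not bounded. This contradicts (M1).

*$Y=Y'$.* By (5.2), $a^{-1}b\in G_Y$. Replacing the two steps by a constant step shortens the path without enlarging its label.

*$Y\sqsubset Y'$, or symmetrically.* We have $aY'=cY'$, and $Y'$ is active at $a$ by (M3b). So $a\to b$ is a $Y'$-descent. Since $G_YG_{Y'}=G_{Y'}$, the path can be shortened with the same label.

*$Y$ and $Y'$ are disjoint and not nested.* Write $a=cs$ and $b=cs'$, with $s\in{}^*G_Y$ and $s'\in{}^*G_{Y'}$. The only domains nested in both $Y$ and $Y'$ are the finitely many annuli $U_j$ around common boundary curves. Apply (M3) successively to these annuli. We obtain a multitwist $t\in{}^*(G_Y\cap G_{Y'})$ such that, for $e=css't$, all $d_{cU_j}(e\mu,\mu)$ are bounded.

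We have $a^{-1}e=s't\in{}^*G_{Y'}$ and $b^{-1}e=st\in{}^*G_Y$. If $U\sqsubseteq cY'$ is not one of the $cU_j$, then $U\not\sqsubseteq cY=bY$, so $d_U(e\mu,b\mu)\le C_Y$ by (M3b). Since $b$ is $Y'$-reduced, so is $e$. Also $Y'$ is active at $a$, by (M3b). Thus $a\to e$ is a $Y'$-descent. Symmetrically, $b\to e$ is a $Y$-descent.

Replacing $c$ by $e$ keeps the length, and it keeps the label because $G_YG_{Y'}=G_{Y'}G_Y$. It lowers the second minimized quantity.

Each case gives a contradiction. So all descents precede all ascents.

**Step 3. Conclusion.**

Let $p$ be the point reached after the descents. By (5.2), every $Y$-descent has the form $g\to\mathfrak g_Y(g)f$ with $f\in G_Y$. Hence there are schemes with $\sigma(\mathbf g)=p=\sigma'(\mathbf h)$ for which $Q_\sigma Q_{\sigma'}^{-1}$ is the label of the path. This pair is admissible, contradicting (5.1). ∎

### 5.3. Property (W)

For a nonzero measured lamination or a nonempty finite set of curves $\lambda$, let $\lambda^\perp$ be the set of curves having zero intersection with $\lambda$. If $\lambda^\perp\ne\emptyset$, put
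$$\partial\lambda=\{c\in\lambda^\perp:\ i(c,c')=0\text{ for all }c'\in\lambda^\perp\}.$$
This is a multicurve. It is nonempty, because it contains the essential boundary curves of the subsurface filled by $\lambda$.

**Proposition 5.3.** *Let $\Gamma<G$ be any subgroup, and let $I$ be the set of nonempty multicurves. Then $(\Gamma,I)$ has property (W).*

*Proof.* **(F)** holds with $m=3$, because a filling pair of curves has finite stabilizer.

**(S).** There are finitely many $G$-orbits of curves. For any two curves $c,c'$, the kernel $(g,h)\mapsto1_{d(gc,hc')\le r}$ on $G$ is a Schur multiplier, by Lemma 5.1 with $Y=S$ and Theorem 5.2. This gives (S).

**(T).** Any two curves are joined by a tight multigeodesic $(m_i)$ [MM2]. Let $\mathcal T$ consist of all subpaths of geodesics $(v_i)$ with $v_i\in m_i$ for such a multigeodesic.

Suppose a vertex of a member of $\mathcal T$ is at distance at least $2$ from both of its endpoints. Then it lies on a tight multigeodesic joining those endpoints. To see this, truncate $(m_i)$, replace the two end multicurves by the endpoints, and tighten at the two positions next to the ends. Tightening preserves tightness at the neighbouring positions [MM2, proof of Lemma 4.5; We, §3].

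We use Bowditch's finiteness theorem [Bo1, Theorem 1.2], in the form stated in [We, §1.1], enlarging $\delta$ if necessary. It gives constants $k,D_1$ with the following property. If $c\in[a,b]$ is at distance more than $r+k$ from $a$ and $b$, then at most $D_1$ curves in $B(c,2\delta)$ lie on tight multigeodesics from $B(a,r)$ to $B(b,r)$.

Take $\kappa=k+2\delta+2$. A vertex as in (T) is within $2\delta$ of some $c\in[a,b]$ with $|d(a,c)-i|\le2\delta$. So (T) holds with $D=(4\delta+1)D_1$.

By Proposition 3.1, (W2) holds for the set $Z$ in (3.1).

**(W1).** The map $h\mapsto[ho]$ extends to a continuous equivariant map $\lambda:\beta\Gamma\to\mathcal{PML}(S)$. Put
$$Z_c=\{\omega:\lambda(\omega)^\perp\ne\emptyset\text{ and }\partial\lambda(\omega)=c\}.$$
These sets are disjoint, and $gZ_c=Z_{gc}$. They are Baire sets, being preimages of Borel subsets of a compact metrizable space.

If $\omega$ lies in none of them, then $\lambda(\omega)$ is minimal and filling. By Klarreich's theorem [Kl], every sequence of curves converging to it in $\mathcal{PML}(S)$ converges to a point of the Gromov boundary of $K$. So for each $R$, some neighbourhood of $\lambda(\omega)$ has the property that $(v|v')_o\ge R$ for all curves $v,v'$ in it. This neighbourhood contains $ho$ for $\omega$-almost all $h$. Hence $\omega\in Z$. ∎

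## 6. Proofs of the main results

We use freely that intertwining into $B\rtimes\Sigma$ implies intertwining into $B\rtimes\Sigma_0$ when $\Sigma_0<\Sigma$ has finite index. The next lemma is the standard mixing argument of [Po2, §3] and [Va1].

**Lemma 6.1.** *Let $M=B\rtimes\Gamma$, $A\subset qMq$, $P=\mathcal N_{qMq}(A)''$ and $\Sigma<H<\Gamma$. Suppose that $A\prec B\rtimes\Sigma$, and that $A\not\prec B\rtimes(\Sigma\cap g\Sigma g^{-1})$ for all $g\notin H$. Then $P\prec B\rtimes H$.*

*Proof.* Put $Q=B\rtimes\Sigma$ and $Q_1=B\rtimes H$. Choose a normal $*$-homomorphism $\vartheta:A\to M_n(Q)$ and a nonzero row $v\in M_{1,n}(qM)$ with $av=v\vartheta(a)$. Cutting down $\vartheta$, we may assume that $\vartheta(q)$ is the support of $E_Q(v^*v)$.

By [Va1, Remark 3.3], there is a net $a_k\in\mathcal U(A)$ such that
$$\|E_{B\rtimes(\Sigma\cap g\Sigma g^{-1})}(xa_kx')\|_2\to0\qquad(x,x'\in M,\ g\notin H).$$
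We have $E_Q(v^*v)\vartheta(a_k)=E_Q(v^*a_kv)$. Together with the support condition, this shows that the Fourier mass of $\vartheta(a_k)$ on each coset $t(\Sigma\cap g\Sigma g^{-1})$, with $t\in\Sigma$ and $g\notin H$, tends to $0$.

Let $u\in\mathcal N_{qMq}(A)$ and $y=v^*uv-E_{Q_1}(v^*uv)$. Then $\vartheta(a)y=y\vartheta(u^*au)$, so
$$\|y\|_2^2=\langle\vartheta(a_k)y,\ y\vartheta(u^*a_ku)\rangle .$$
Approximate $y$ in $\|\cdot\|_2$ by a finite Fourier sum supported outside $H$. A pair of terms indexed by $g,g'\notin H$ involves only the Fourier coefficients of $\vartheta(a_k)$ on $\Sigma\cap g'\Sigma g^{-1}$. This set is empty or is one of the cosets above. So the right side tends to $0$, and $y=0$.

Thus $v^*Pv\subset M_n(Q_1)$. In the $P$-$Q_1$-subbimodule of $qL^2(M)$ generated by the entries of $v$, any two vectors therefore satisfy $\xi^*\xi'\in L^1(Q_1)$. An orthonormal basis over $Q_1$ then consists of partial isometries with orthogonal ranges. So this nonzero bimodule has $Q_1$-dimension at most $1$, and $P\prec Q_1$. ∎

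**Proof of Theorem B.** Assume that alternatives 1 and 3 fail.

*Relatively hyperbolic case.* By Proposition 4.2 and Theorem 2.2, $A\prec B\rtimes\Gamma_v$ for some vertex stabilizer $\Gamma_v$. This group is infinite, since $A\not\prec B$. In a fine graph, two vertices are joined by finitely many geodesics. Since edge stabilizers are finite, $\Gamma_v\cap\Gamma_w$ is finite for $v\ne w$. Lemma 6.1 with $\Sigma=H=\Gamma_v$ gives alternative 2.

*Mapping class group case.* For a nonempty finite set of curves $F$, let $\Sigma_F$ be its pointwise stabilizer in $\Gamma$. By Proposition 5.3 and Theorem 2.2, $A\prec B\rtimes\Sigma_F$ for some $F$.

The set $F^\perp$ consists of the curves that can be isotoped off the subsurface filled by $F$. So strict chains of such sets have bounded length. Choose $F$ with $A\prec B\rtimes\Sigma_F$ and $F^\perp$ minimal. Since $A\not\prec B$, the group $\Sigma_F$ is infinite. Hence $F$ does not fill $S$, and $F^\perp\ne\emptyset$.

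Let $H\supset\Sigma_F$ be the stabilizer in $\Gamma$ of the set $F^\perp$. For $g\notin H$, the bound on chains rules out $F^\perp\subset gF^\perp$. Thus $(F\cup gF)^\perp\subsetneq F^\perp$. Since $\Sigma_{F\cup gF}=\Sigma_F\cap g\Sigma_Fg^{-1}$, minimality and Lemma 6.1 give $P\prec B\rtimes H$. The group $H$ preserves the multicurve $\partial F$, so a finite index subgroup of $H$ fixes a curve. This gives alternative 2. ∎

**Proof of Theorem A.** Let $A$ be a Cartan subalgebra of $M=L^\infty(X)\rtimes\Gamma$. Put $M_i=L^\infty(X)\rtimes\prod_{j\ne i}\Gamma_j$, so that $M=M_i\rtimes\Gamma_i$. Since $\Gamma_i$ is nonamenable, $M$ is not amenable relative to $M_i$.

If $\Gamma_i$ has type (a), then [PV2, Theorem 1.4] says that alternative 1 or 3 of Theorem B holds. So $A\prec M_i$.

If $\Gamma_i$ has type (b) or (c), the subgroups in alternative 2 have infinite index in $\Gamma_i$. Hence $M$ does not intertwine into the corresponding crossed products. Theorem B again gives $A\prec M_i$.

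As in the proof of [PV2, Theorem 1.1], a regular subalgebra of the factor $M$ that intertwines into every $M_i$ intertwines into $L^\infty(X)$. By [Po1, Theorem A.1], the Cartan subalgebras $A$ and $L^\infty(X)$ are unitarily conjugate. ∎

**Proof of Corollary C.** By Theorem A, the isomorphism can be chosen to carry $L^\infty(X)$ onto $L^\infty(Y)$. So the actions are orbit equivalent. Kida proved that, for these groups $\Gamma$, orbit equivalence implies virtual conjugacy [Ki, Theorem 1.1]. Under the additional hypotheses it implies conjugacy [Ki, Theorem 1.2(ii)]. ∎
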